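\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\boldsymbol\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}
\title[Single periodic orbits of typical conductor]{Single periodic torus orbits of typical conductor and applications}
\author{Claude}
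\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real field of prime degree $n\ge3$. We prove that, as $m\to\infty$ in a set of density one, each single periodic orbit of the diagonal group attached to an invertible ideal of $\Z+m\cO_K$ equidistributes in the space of lattices. We do not average over the class group, and the primes dividing $m$ are not fixed. As an application, if $1,\alpha_1,\dots,\alpha_{n-1}$ is a basis of $K$, then for almost all $m$ the best approximations of $m\vec\alpha$ asymptotically obey the law of a random vector. The proof combines an auxiliary polynomial argument in the style of Roth with a high entropy method at finite scale.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Let $G=\SL_n(\R)$, let $X=G/\SL_n(\Z)$ be the space of unimodular lattices in $\R^n$, and let $\mu_X$ be its invariant probability measure. Let $A<G$ be the group of positive diagonal matrices. Let $K$ be a totally real field of degree $n$, with ring of integers $\cO$ and embeddings $\sigma=(\sigma_1,\dots,\sigma_n)$. For a full lattice $M\subset K$, let $x_M\in X$ be $\sigma(M)$ rescaled to covolume one. The orbit $Ax_M$ is compact, and we write $\mu_M$ for its $A$-invariant probability measure.

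\begin{problem}\label{prob}
For which sequences of lattices $M_i$ does $\mu_{M_i}$ converge to $\mu_X$?
\end{problem}

Three groups of results bear on this problem.
\begin{itemize}
\item If one averages over a class group, the resulting \emph{packets} of orbits equidistribute. This is due to Duke \cite{Du} for $n=2$ and to Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV2} for $n=3$. It was recently extended to every prime $n$ in \cite{O}. See also \cite{BO} for a fixed field.
\item Single orbits can lose mass or have non-ergodic limits, even in higher rank \cite{ELMV1,SY}. It was conjectured in \cite{ELMV1} that this does not happen when the volume of the orbit is at least a fixed power of its discriminant. What is proved there is that a limit probability measure of such orbits has positive entropy. This accounts for only a part of the mass.
\item Single orbits in a fixed field do equidistribute along certain sequences that involve a \emph{fixed finite set of primes}. This was shown by Aka and Shapira \cite{AS} for $n=2$. Shapira and Zheng \cite{SZ} proved it for all $n$, through an $S$-arithmetic form of the theorem of Eskin, Mozes and Shah \cite{EMS}.
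\end{itemize}
When the primes vary, no fixed $S$-arithmetic extension of $X$ is available, and for $n=2$ an example of Ubis \cite{AS} shows that all the mass can escape. Aka and Shapira ask for conditions that restore equidistribution, and Shapira and Zheng ask whether the escape persists in higher rank. We show that in prime degree $n\ge3$, for almost all conductors, no mass escapes and every single orbit equidistributes.

\subsection{The main example}
Fix an integer $c\ge1$. We say that a lattice $M\subset\cO$ has \emph{level} $m$ if $[\cO:M]$ divides $cm^n$ and there is $\xi\in M$ with
\[
M\subset\Z\xi+m\cO,\qquad \gcd(\Nm\xi,m)\mid c .
\]
Each of the following lattices is a $K^\times$-multiple of a lattice of level $m$, with $c$ independent of $m$.
\begin{enumerate}[(a)]
\item The lattice $\Z+m\alpha_1\Z+\dots+m\alpha_{n-1}\Z$, for a fixed basis $1,\alpha_1,\dots,\alpha_{n-1}$ of $K$.
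\item Any invertible ideal of the order $\Z+m\cO$. Up to scaling it equals $\Z\xi+m\mathfrak b$, where $\mathfrak b$ is one of finitely many ideals of $\cO$ and $\xi$ generates $\mathfrak b/m\mathfrak b$.
\item For $n=3$, the lattice $\Z+m\alpha\Z+m^2\alpha^2\Z$, for a fixed generator $\alpha$ of $K$.
\end{enumerate}

\begin{theorem}\label{main}
Let $K$ be a totally real field of prime degree $n\ge3$ and let $c\ge1$. There is a set $\mathcal M\subset\mathbb N$ of natural density one with the following property. If $m_i\in\mathcal M$, $m_i\to\infty$, and $M_i$ is any lattice of level $m_i$, then $\mu_{M_i}\to\mu_X$.
\end{theorem}

\begin{remark}
In (b) the packet has volume $m^{n-1+o(1)}$, and a single orbit is not known to fill more than a polynomially small part of it. So Theorem \ref{main} does not follow from results on packets. About the order of a unit modulo a large prime $p\mid m$ we use only the elementary lower bound $p^{1/3}$. The theorem is unconditional. It does not cover all $m$, prime $m$, composite $n$ or $n=2$, and it gives no rate.
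\end{remark}

\subsection{An application: best approximations of algebraic vectors}
Fix the Euclidean norm or the sup norm on $\R^{n-1}$. To each best approximation of a vector, Shapira and Weiss \cite{SW} attach its directional lattice, its displacement and its residue classes. They prove that these data equidistribute with respect to a measure $\nu_{\rm best}$ for Lebesgue almost every vector. If $1,\alpha_1,\dots,\alpha_{n-1}$ is a basis of a totally real field, the data of $\vec\alpha=(\alpha_1,\dots,\alpha_{n-1})$ equidistribute with respect to a different measure $\nu_{\rm best}^{\vec\alpha}$.

\begin{theorem}\label{best}
Let $n\ge3$ be prime and let $1,\alpha_1,\dots,\alpha_{n-1}$ be a basis of a totally real subfield of $\R$. Then $\nu_{\rm best}^{m\vec\alpha}\to\nu_{\rm best}$ as $m\to\infty$ in a set of density one.
\end{theorem}

The corresponding result of \cite{SZ} multiplies the coordinates by powers of one fixed integer.

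\subsection{Limiting distributions of periodic orbits}
Theorem \ref{main} rests on two results, neither of which requires $n$ to be prime. Let $\mathcal U$ be the group of totally positive units of $K$ and let $L$ be the Galois closure of $K$. By Minkowski's theorem a lattice of index $I$ in $\cO$ has a nonzero vector of length $O(I^{1/n})$. The first result says that along an orbit of $\mathcal U$ this exponent can rarely be improved, even when the orbit has only $I^\rho$ elements.

\begin{theorem}\label{short}
Let $K$ be totally real of degree $n\ge2$ and let $\rho,\eta>0$. There is $\kappa>0$ such that the following holds for all large $I$. Let $M\subset\cO$ be a lattice of index $I$, let $p\ge I^\rho$ be a prime, and suppose $M\subset\Z\xi+p\cO$ with $\xi\in\cO$ prime to $p$. Suppose that for some prime $\mathfrak p\mid p$ of $L$ and all $i\ne j$, the character $\sigma_i/\sigma_j$ takes at least $I^\rho$ values modulo $\mathfrak p$ on $\mathcal U$. Let $H$ be the image of $\mathcal U$ in $(\cO/I\cO)^\times$. Then
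\[
\#\{u\in H:\ \|\sigma(v)\|\le I^{1/n-\eta}\text{ for some }v\in uM\setminus p\cO\}\le I^{-\kappa}|H| .
\]
\end{theorem}

The second result is a criterion for equidistribution. Let $\lambda_1(x)$ be the length of a shortest nonzero vector of $x\in X$. A \emph{cut} is a proper nonempty subset $J\subset\{1,\dots,n\}$. Let $B_J(R)$ be the set of $g\in G$ such that all entries of $g-1$ have absolute value at most $1/(100n)$, and $|g_{ij}|\le e^{-R}/(100n)$ whenever exactly one of $i,j$ lies in $J$.

\begin{theorem}\label{rigid}
Let $n\ge3$, let $\mu_i$ be $A$-invariant probability measures on $X$, and let $T_i\to\infty$. Assume the following.
\begin{enumerate}[\rm(i)]
\item For every $\eta>0$ we have $\mu_i\{x:\lambda_1(x)\le e^{-\eta T_i}\}\to0$.
\item There are $\theta>0$ and arbitrarily small $\tau>0$ such that, for every cut $J$, there are Borel sets $E_i$ with $\mu_i(E_i)\to1$ and, for large $i$,
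\[
\sup_{x\in X}\mu_i\bigl(E_i\cap B_J(\tau T_i)x\bigr)\le e^{-\theta\tau T_i}.
\]
\end{enumerate}
Then $\mu_i\to\mu_X$.
\end{theorem}

\subsection{About the proof}
We apply Theorem \ref{rigid} with $T_i=\log m_i$. The large prime factors of $m$ give (i), and the smaller ones give (ii).

Condition (i) comes from Theorem \ref{short}, which is proved in \S\S\ref{coarse}--\ref{nondiv}. We construct an auxiliary multilinear form using the law of large numbers, as in Roth \cite{Ro} and Faltings--W\"ustholz \cite{FW}. It forces the short vectors to satisfy algebraic relations compatible with the group law of $H$. In place of a zero estimate we recognize an algebraic group behind these relations, following the approach of Hrushovski \cite{Hr} and Bays--Breuillard \cite{BB} to the Elekes--Szab\'o theorem. Height bounds show that the group is unipotent, and reduction modulo $\mathfrak p$ then gives a contradiction.

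Theorem \ref{rigid} is proved in \S\S\ref{growth}--\ref{mr}. It is a finite scale form of the high entropy method of Einsiedler and Katok \cite{EK}. The commutator relation is exploited through Bourgain's projection theorem \cite{Bo}; see \cite{BH} for a related use of that theorem.

Condition (ii) is verified in \S\S\ref{hecke}--\ref{proofs}. A typical $m$ has prime factors $q=m^\tau$ with $\tau$ arbitrarily small. For such $q$ the orbit contains many $q$-Hecke neighbours of each of its own points. We separate them by a subalgebra argument in the spirit of Bourgain--Lindenstrauss \cite{BL} and Silberman--Venkatesh \cite{SV}. This is the only essential use of the primality of $n$.

\section{Coarse dimension}\label{coarse}

We work in an ultrapower of $(V_{\omega+\omega},\in)$ over a nonprincipal ultrafilter on $\mathbb N$, with a constant symbol for an infinite number $D$. For an internal finite set $Z$ put $\dd(Z)=\st(\log|Z|/\log D)$. For a tuple $a$ and a countable set $C$, let $\dd(a/C)$ be the infimum of $\dd(Z)$ over the $C$-definable sets $Z\ni a$. All tuples below have finite $\dd$. Since cardinalities are definable, the following facts hold \cite{Hr}, \cite[\S2]{BB}.
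\begin{itemize}
\item $\dd(ab/C)=\dd(a/bC)+\dd(b/C)$. We call $a,b$ \emph{independent over} $C$ if $\dd(a/bC)=\dd(a/C)$.
\item A $C$-definable finite set $Z\neq\emptyset$ contains a point $a$ with $\dd(a/C)=\dd(Z)$.
\item Given countable sets $C\subset C'$, every $a$ has a \emph{copy over} $C$, that is, a tuple $a'$ with the same type over $C$ and $\dd(a'/C')=\dd(a/C)$.
\end{itemize}
When we take a copy, $C'$ always contains everything chosen before.

A number is \emph{moderate} if its height is at most $D^{O(1)}$. Let $k_C$ be the field of moderate $a\in{}^*\Q$ with $\dd(a/C)=0$. It is relatively algebraically closed in ${}^*\Q$, so the locus of a tuple over $k_C$ is geometrically irreducible. We call $C$ the \emph{base} and omit it from the notation, writing $k=k_C$ and $k_x=k_{C\cup\{x\}}$. Adding elements with $\dd=0$ to the base changes nothing, and we do so without comment. In particular, the coefficients of any algebraic relation over $k$ are put in the base before copies are taken.

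\begin{lemma}\label{disj}
If $a,b$ are independent, then $k_a$ and $k_b$ are linearly disjoint over $k$. The same holds with ${}^*\Q$ replaced by an internal finite field of size $D^{O(1)}$.
\end{lemma}
\begin{proof}
Let $p\in k_a^l$ have coordinates linearly independent over $k$, and let $q\in k_b^l$ satisfy $p\cdot q=0$. We show that $q=0$. Consider pairs $(p',W)$, where $W\subset q^\perp$ is a subspace spanned by moderate vectors, $p'\in W$ has the type of $p$ over $q$, and $p'$ is independent of $(q,W)$. The pair $(p,q^\perp)$ is one such. Choose a pair with $r=\dim W$ minimal, and take copies $p_1,\dots,p_r$ of $p'$ over $(q,W)$.

If some $p_j$ lay in the span $W'$ of its predecessors, then $(p_j,W')$ would be a smaller pair. So $p_1,\dots,p_r$ span $W$. This tuple is also independent of $W$, whence $\dd(W)=0$ and $W$ is defined over $k$. Linear independence over $k$ depends only on the type, by saturation. Hence $W$ is the whole space and $q=0$.
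\end{proof}

In particular, a tuple from $k_a$ has the same locus over $k_b$ as over $k$. Also $k_{ac}\cap k_{bc}=k_c$ whenever $a,b$ are independent over $c$.

Let $H$ be an internal finite abelian group in the base, written additively, with $\dd(H)<\infty$. We call $x_1,\dots,x_r\in H$ \emph{independent generics} if $\dd(x_1,\dots,x_r)=r\dd(H)$. This property is preserved by the action of $\operatorname{GL}_r(\Z)$.

\section{An auxiliary result in group theory}\label{groups}

\begin{proposition}\label{unip}
Let $x,t\in H$ be independent generics, let $y=x+t$, and let $\gamma$ be a tuple with entries in $k_y$ and in the compositum $k_xk_t$. After enlarging the base, there are $d\ge0$, independent generics $s_1,s_2$ with sum $s_3$, and points $\varphi_i\in k_{s_i}^d$, each generic in $\mathbb A^d$ over $k$, such that
\[
\varphi_1+\varphi_2=\varphi_3,\qquad y-s_3\text{ is in the base},\qquad \gamma\in k(\varphi_3).
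\]
\end{proposition}

\begin{proof}
\emph{Step 1: birational maps.} Choose a tuple $\beta$ in $k_t$ with $\gamma\in k_x(\beta)$, and let $\mathcal B$ be its locus. Then $\gamma=f(\beta)$ for a rational map $f$ on $\mathcal B$ defined over $k_x$. Consider the vector space of tuples $(P,Q)$ of polynomial functions on $\mathcal B$, of a large fixed degree, such that $P=fQ$. Let $\alpha$ be its normalized Pl\"ucker coordinates. Then $\alpha$ has entries in $k_x$, and $f$ is defined over $k(\alpha)$. Let $\mathcal A$ be the locus of $\alpha$.

Take copies $(t_i,\beta_i,\gamma_i)$, $1\le i\le r$, of $(t,\beta,\gamma)$ over $(x,\alpha)$, and put $y_i=x+t_i$. The $\beta_i$ are independent generic points of $\mathcal B$ over $k_x$. So for large $r$ our vector space is cut out by the equations $P(\beta_i)=\gamma_iQ(\beta_i)$. Hence
\begin{equation}\label{can}
\gamma_i\in k(\alpha,\beta_i),\qquad \alpha\in k(\beta_1,\gamma_1,\dots,\beta_r,\gamma_r).
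\end{equation}
Denote $(x,\alpha,(\beta_i)_i)$ by $(x_0,\alpha_0,(\beta_{i,0})_i)$. For $a=1,2$ take a copy $(x_a,\alpha_a,(\beta_{i,a})_i)$ of it over $(y_i,\gamma_i)_i$. Then $t,x_0,x_1,x_2,y_1,\dots,y_r$ are independent generics, and $\beta_{i,a}$ has entries in $k_{y_i-x_a}$.

Fix $a\neq b$, and put $s=x_a-x_b$ and $\bar t=(y_i-x_a)_i$. By \eqref{can}, $\alpha_a\in k_{\bar t,s}(\alpha_b)$. The fields $k_{\bar t,s}$ and $k_{x_a,s}$ are linearly disjoint over $k_s$, and the latter contains $\alpha_a$ and $\alpha_b$. Therefore $\alpha_a\in k_s(\alpha_b)$, and symmetrically $\alpha_b\in k_s(\alpha_a)$. As $\alpha_b$ is generic in $\mathcal A$ over $k_s$, we get $\alpha_a=g_{ab}(\alpha_b)$ for a birational self-map $g_{ab}$ of $\mathcal A$ defined over $k_s$.

Put $s_1=x_0-x_1$, $s_2=x_1-x_2$, and $(g_1,g_2,g_3)=(g_{01},g_{12},g_{02})$. Then $g_i$ is defined over $k_{s_i}$. Since $\alpha_2$ is generic over $k_{s_1,s_2}$, we have $g_1g_2=g_3$. Now add $x_2$ and $t$ to the base. The elements $s_1,s_2$ remain independent generics, $y-s_3=x_2+t$, and $\gamma\in k(g_3)$. Here we identify a birational map with the Chow coordinates of its graph.

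\emph{Step 2: an algebraic group.} Let $V_i$ be the locus of $g_i$. Any two of the $g_i$ form a generic point of the product of their loci. Add to the base a copy $(g_1^0,g_2^0,g_3^0)$ of the triple. Generically we have $V_1g_2^0=V_3=g_1^0V_2$. So the maps
\[
h_1=(g_1^0)^{-1}g_1,\qquad h_2=g_2(g_2^0)^{-1},\qquad h_3=h_1h_2
\]
have one and the same locus $V$. Each of them is rational over the other two, and any two form a generic point of $V\times V$. Composition is therefore an associative birational group law on $V$. By Weil's theorem \cite{We}, $V$ with this law is $k$-birational to a connected algebraic group $\bG$. We obtain generic points $\varphi_i\in\bG(k_{s_i})$ with $\varphi_1\varphi_2=\varphi_3$ and $\gamma\in k(\varphi_3)$.

\emph{Step 3: $\bG$ is commutative.} Take a copy of the triple $(s_i,\varphi_i)_i$ over $(s_2,\varphi_2)$, marked by stars, so that $\varphi_1^*\varphi_2=\varphi_3^*$. Then take a copy of both triples over $(s_3,\varphi_3,s_1^*,\varphi_1^*)$, marked by primes. Put $w=s_2'-s_2$. The elements $s_1,s_2,s_3^*,w$ are independent generics, and
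\[
\varphi_2'\varphi_2^{-1}=(\varphi_1')^{-1}\varphi_1,\qquad \varphi_2^{-1}\varphi_2'=(\varphi_3^*)^{-1}(\varphi_3^*)' .
\]
The left sides are defined over $k_{s_2,w}$. The right sides are defined over $k_{s_1,w}$ and $k_{s_3^*,w}$ respectively. So both $h=\varphi_2^{-1}\varphi_2'$ and $\varphi_2h\varphi_2^{-1}$ lie in $\bG(k_w)$. As $\varphi_2$ is generic over $k_w$, the element $h$ is central. But $h$ is generic over $k$, so $\bG$ is commutative.

\emph{Step 4: $\bG$ is linear.} Let $\mathbb B$ be an abelian variety quotient of $\bG$, with a projective embedding over $k$. Let $P_i$ be the image of $\varphi_i$. Since $P_1+P_2=P_3$ and the $P_i$ are pairwise independent, they have a common dimension $\varsigma=\dd(P_i)$. Their heights are at most $D^b$ for some standard $b$.

Given $\eps>0$, choose definable sets $Z_i\ni P_i$ of points of height at most $D^b$, with $\dd(Z_i)\le\varsigma+\eps$. The set of solutions of $z_1+z_2=z_3$ in $Z_1\times Z_2\times Z_3$ has $\dd\ge2\varsigma$. Fix a standard integer $\ell$. The Balog--Szemer\'edi--Gowers and Pl\"unnecke--Ruzsa theorems \cite{TV} give $Z\subset Z_1$ with $\dd(Z)\ge\varsigma-O(\eps)$ and $\dd(\ell Z-Z)\le\varsigma+O_\ell(\eps)$. By the pigeonhole principle there is $z$ such that
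\[
\dd\{P\in Z:\ell P-z\in Z\}\ge\varsigma-O_\ell(\eps).
\]
The corresponding points $(P,\ell P-z)$ have height at most $D^{2b}$ in the Segre embedding. They lie on the graph of $P\mapsto\ell P-z$. Every $j$-dimensional subvariety of this graph has degree at least $\ell^{2j}$, because $[\ell]^*$ multiplies numerical classes of divisors by $\ell^2$.

We now use Broberg's theorem \cite{Br}, as stated in \cite[\S2]{ELV}. Let $W\subset\mathbb P^N_\Q$ be irreducible, of dimension $j\ge1$ and degree $e$. Then the rational points of $W$ of height at most $B$ lie on $O(B^{(j+2)/e^{1/j}})$ divisors of $W$ of degree $O(1)$, with constants depending only on $N$ and $e$. Following \cite{ELV}, we apply this to the graph, then to the components of the divisors obtained, and so on. It bounds the number of our points by $D^{O(\ell^{-2})}$, where the implied constant depends only on $b$ and $\dim\mathbb B$. Letting $\eps\to0$ and then $\ell\to\infty$ gives $\varsigma=0$. So the generic point $P_3$ is $k$-rational, and $\mathbb B=0$. By Chevalley's theorem, $\bG$ is the product of a torus and $\bG_a^d$.

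\emph{Step 5: the torus is trivial.} Otherwise there is a nontrivial character $\chi$ of $\bG$, defined over a finite extension of $k$. The values $z_i=\chi(\varphi_i)$ are moderate elements of an internal number field of bounded degree. They satisfy $z_1z_2=z_3$ and $\dd(z_i/s_i)=0$. Let $\mathfrak n_i$ be the numerator ideal of $z_i$. Then $\mathfrak n_3$ divides $\gcd(\mathfrak n_3,\mathfrak n_1)\gcd(\mathfrak n_3,\mathfrak n_2)$.

An ideal of moderate norm has $D^{o(1)}$ divisors. So $\gcd(\mathfrak n_3,\mathfrak n_1)$ has dimension zero over each of the independent elements $s_1$ and $s_3$, and hence has dimension zero. The same holds for the other factor, so $\dd(\mathfrak n_3)=0$. The denominator is treated in the same way. There are only $(\log D)^{O(1)}$ units of height $D^{O(1)}$, so $\dd(z_3)=0$. Then $z_3$ is algebraic over $k$, which contradicts the genericity of $\varphi_3$.
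\end{proof}

\section{Nondivergence: proof of Theorem \ref{short}}\label{nondiv}

We may assume $\eta<1/n$. Suppose that the theorem fails. Passing to the ultrapower, we get data $M,I,p,\mathfrak p,\xi,H$ with $I$ infinite, such that, with $D=I$, the set $E\subset H$ in the statement satisfies $\dd(E)=\dd(H)$. We write $H$ additively and denote by $M_y$ the translate of $M$ by $y\in H$. Choose an internal function $v$ on $E$ with
\[
v(y)\in M_y\setminus p\cO,\qquad\|\sigma(v(y))\|\le I^{1/n-\eta}.
\]
Put all these data in the base. Coordinates on $K$ refer to a fixed basis of $\cO$.

\begin{lemma}\label{aux}
There is a standard $N$ with the following property. For all $t_1,\dots,t_N\in H$ there is a nonzero multilinear form $\Phi$ on $K^N$, with coefficients in $k_{t_1,\dots,t_N}$, such that
\[
\Phi(v(x+t_1),\dots,v(x+t_N))=0\quad\text{whenever }x+t_1,\dots,x+t_N\in E.
\]
\end{lemma}
\begin{proof}
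Let $N$ be a large multiple of $n$, and let $K^\times$ act diagonally on $K^{\otimes N}$, the tensor product being over $\Q$. Let $W$ be the subspace on which it acts by $\Nm^{N/n}$, and let $\pi$ be the equivariant projection onto $W$. Both are defined over $\Q$, and
\[
w=\dim W=N!/((N/n)!)^n\ge n^N/(N+1)^n .
\]
Since $\mathcal U$ acts trivially on $W$, the lattice
\[
\Xi=\pi(M_{x+t_1}\otimes\dots\otimes M_{x+t_N})
\]
does not depend on $x$.

We bound its index in $\pi(\cO^{\otimes N})$ from below. Let $l^e$ be a prime power exactly dividing $I$. At $l$, each $M_y$ has the same elementary divisors $l^{e_1},\dots,l^{e_n}$ in $\cO$, and $\sum e_j=e$. Those of the tensor product have the exponents $e_{j_1}+\dots+e_{j_N}$. The valuation of the index of $\Xi$ is at least the sum of the $w$ smallest of these exponents. By Hoeffding's inequality, at most $n^Ne^{-N\eta^2/8}$ of them are less than $Ne(1/n-\eta/4)$. For large $N$ this number is at most $\eta w/4$. Hence the index is at least $I^{wN(1/n-\eta/2)}$.

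On the other hand, the vectors $\pi(v(x+t_1)\otimes\dots\otimes v(x+t_N))\in\Xi$ have length $O_N(I^{N(1/n-\eta)})$. So any $w$ of them are linearly dependent. As $x$ varies they span a proper subspace of $W$, which has moderate height and is definable from $t_1,\dots,t_N$. Take a nonzero linear form on $W$ vanishing on this subspace, and compose it with $\pi$.
\end{proof}

\begin{lemma}\label{rel}
After enlarging the base, there are independent generics $x,t$ with $y=x+t\in E$, and a nonzero linear form $\omega$ on $K$ with coefficients in $k_y\cap k_xk_t$, such that $\omega(v(y))=0$.
\end{lemma}
\begin{proof}
Choose independent generics $x\in H$ and $y\in E$, and put $t=y-x$. Take copies $t_1,\dots,t_N$ of $t$ over $x$. Let $v_a=v(x+t_a)$, and let $\Phi$ be given by Lemma \ref{aux}. Let $a$ be the least index for which $\Phi(v_1,\dots,v_a,\cdot,\dots,\cdot)$ vanishes identically. Inserting suitable basis vectors in the last $N-a$ places of $\Phi(v_1,\dots,v_{a-1},\cdot,\dots,\cdot)$, we get a nonzero linear form that kills $v_a$. Add all $t_b$ with $b\ne a$ to the base. The coefficients of the form then lie in $k_xk_{t_a}$.

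Now consider all enlargements of the base, all independent generics $x,t$ with $y=x+t\in E$, and all nonzero forms $\omega$ over $k_xk_t$ that kill $v(y)$. Choose one for which $\omega$ has the fewest nonzero coefficients, and scale one of them to $1$. Take a copy $(x',t',\omega')$ of $(x,t,\omega)$ over $y$, and put $s=x-x'=t'-t$. Over the base enlarged by $s$, the elements $x,t$ are still independent generics, and both $\omega$ and $\omega'$ have coefficients in $k_{s,x}k_{s,t}$. The form $\omega-\omega'$ kills $v(y)$ and has fewer nonzero coefficients, so $\omega=\omega'$. Thus the coefficients of $\omega$ lie in $k_{x,t}\cap k_{x',t'}=k_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Apply Proposition \ref{unip} to the coefficients of $\omega$. After clearing denominators we get polynomials $\omega_1,\dots,\omega_n$ in $d$ variables over $Lk$, not all zero, with
\begin{equation}\label{relation}
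\sum_j\omega_j(\varphi_3)\,\sigma_j(v(y))=0 .
\end{equation}
We want to reduce this modulo $\mathfrak p$. The residue field has characteristic zero, since $p$ is infinite. Let $\mathfrak f$ and $\mathfrak f_s$ be its subfields of elements with $\dd=0$ over the base and over $s$.

We first record a standard observation. Suppose $z_1+z_2=z_3$ in a commutative algebraic group over $\mathfrak f$, where $z_i$ is defined over $\mathfrak f_{s_i}$. \emph{Then the loci $W_i$ of the $z_i$ are cosets of one connected algebraic subgroup.} Indeed, by Lemma \ref{disj} the $W_i$ have equal dimensions and $W_1+W_2\subset W_3$. So $W_1+z=W_3$ for all $z\in W_2$. The stabilizer of $W_3$ then contains $W_2-W_2$, and the claim follows by comparing dimensions.

Next we normalize the $\varphi_i$. Since $p\ge D^\rho$, nonzero moderate numbers have standard $p$-adic valuation. Multiplying by a power of $p$, we may assume that the $\varphi_i$ are $p$-integral. Suppose that the reduction $\bar\varphi_3$ is not generic in $\mathbb A^d$. By the observation, applied over $\mathbb F_p$, there are a linear form $\lambda$ and constants $c_1,c_2$, all with integer entries in $k$, such that
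\[
\lambda(\varphi_i)\equiv c_i\pmod p\quad(i=1,2,3),\qquad c_3=c_1+c_2,
\]
and one coefficient of $\lambda$ equals $1$. Replace the corresponding coordinate of $\varphi_i$ by $(\lambda(\varphi_i)-c_i)/p$. This preserves integrality and the conclusions of Proposition \ref{unip}.

This process stops. To see this, take $d+1$ copies $\varphi^{(0)},\dots,\varphi^{(d)}$ of $\varphi_3$ over all the constants that the process uses. The determinant of the vectors $\varphi^{(a)}-\varphi^{(0)}$ is nonzero and moderate. Each step divides it by $p$ and leaves it $p$-integral. So we may assume that $\bar\varphi_3$ is generic in $\mathbb A^d$ over $\mathfrak f$.

Scale the $\omega_j$ so that their coefficients are $\mathfrak p$-integral and not all divisible by $\mathfrak p$. Let $\chi_j$ be the character of $H$ given by $\sigma_j$ modulo $\mathfrak p$. Since $M\subset\Z\xi+p\cO$ and $v(y)\notin p\cO$, the reduction of $(\sigma_j(v(y)))_j$ is a nonzero multiple of $(\sigma_j(\xi)\chi_j(y))_j$. As $y-s_3$ is in the base, \eqref{relation} gives
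\[
\sum_j b_j\,\bar\omega_j(\bar\varphi_3)\,\chi_j(s_3)=0\quad\text{with }b_j\in\mathfrak f^\times .
\]
By the observation, the locus of $(\bar\varphi_3,(\chi_j(s_3))_j)$ in $\bG_a^d\times\bG_m^n$ is a coset of a connected subgroup. It is therefore the product of $\mathbb A^d$ and a coset of a torus. For $i\ne j$ we have $\dd(\chi_i(s_3)/\chi_j(s_3))\ge\rho$, by hypothesis and because $s_3$ is generic. So the $n$ coordinates restrict to distinct characters of this torus. By linear independence of characters all $\bar\omega_j$ vanish, which is a contradiction.
\end{proof}

\section{Growth rates of measures of boxes}\label{growth}

In this section and the next, $\mu_i$ and $T_i$ are as in Theorem \ref{rigid}. Let $\mu$ and $T$ be their ultraproducts along an arbitrary nonprincipal ultrafilter. The words ``almost every'' and the space $L^1$ refer to the Loeb measure of $\mu$.

For $x\in X$ let $\nu_x$ be the pullback of $\mu$ to $G$ under the covering $g\mapsto gx$. For an internal Borel set $E$, let $\nu_x^E$ be the pullback of $\mu|_E$. We have $\nu_{gx}(S)=\nu_x(Sg)$ for $g\in G$, and $\nu_{ax}(S)=\nu_x(a^{-1}Sa)$ for $a\in A$. Moreover, for $\psi\ge0$,
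\begin{equation}\label{mt}
\iint\psi(g,x)\,d\nu_x(g)\,d\mu(x)=\iint\psi(g^{-1},gx)\,d\nu_x(g)\,d\mu(x).
\end{equation}
This expresses the symmetry of the measure on $(G\times G)/\SL_n(\Z)$ induced by the square of the lift of $\mu$.

Let $\cC$ be the cone of real matrices $r$ with $r_{ii}=0$ and $r_{ik}\le r_{ij}+r_{jk}$ for all $i,j,k$. It is closed under the entrywise maximum $\vee$. It is also invariant under adding $\partial t=(t_i-t_j)_{ij}$, where $t\in\R^n$ has sum zero. Write $\Sigma r=\sum r_{ij}$. For $r\in\cC$ the norm $\|g\|_r=n\max|g_{ij}|e^{Tr_{ij}}$ is submultiplicative. For standard $0<c\le1/10$ put
\[
B_c(r)=\{g\in G:\|g-1\|_r\le c\}.
\]
Products and inverses of such boxes lie in boxes with the same $r$ and a slightly larger total width. The Haar measure of $B_c(r)$ is $\asymp e^{-T\Sigma r}$. Define
\[
F(r,x)=-\st\bigl(T^{-1}\log\nu_x(B_c(r))\bigr),\qquad a_t=\exp(T\diag t).
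\]

\begin{lemma}\label{basic}
For fixed parameters, the following statements hold for almost every $x$.
\begin{enumerate}[\rm(a)]
\item $F(r,x)$ does not depend on $c$. For $x\in E$ it is unchanged when $\nu_x$ is replaced by $\nu_x^E$.
\item If $r\le r'$, then $0\le F(r',x)-F(r,x)\le\Sigma(r'-r)$.
\item $F(0,x)=0$ and $F(r,a_tx)=F(r+\partial t,x)$.
\item If $q,r,r'\in\cC$ and $q\le r,r'$, then $F(r,x)+F(r',x)\ge F(q,x)+F(r\vee r',x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r\le r'$, $S=B_c(r)$ and $B=B_{c'}(r')$. By \eqref{mt},
\[
\int_E\frac{\nu_x(S)}{\nu^E_x(B)}\,d\mu=\int_X\int_{S^{-1}}\frac{d\nu_x^E(g)}{\nu_x^E(Bg)}\,d\mu .
\]
By comparing Haar measures, we can cover $S^{-1}$ by $O(e^{T\Sigma(r'-r)})$ sets $S_l$ with $S_lS_l^{-1}\subset B$. Each $S_l$ contributes at most $1$ to the inner integral. Markov's inequality now gives (a) and (b).

By hypothesis (i), $\lambda_1(x)\ge e^{-o(T)}$ for almost every $x$. The map $g\mapsto gx$ has multiplicity $O(\lambda_1(x)^{-O(1)})$ on $B_c(0)$, so $F(0,x)\ge0$. The set $\{\lambda_1\ge e^{-\eta T}\}$ is covered by $e^{O(\eta T)}$ sets $B_{c/4}(0)x_l$. Those of measure less than $e^{-b\eta T}$, for a large constant $b$, have infinitesimal total measure. Letting $\eta\to0$ gives $F(0,x)\le0$. The second part of (c) holds because $a_t^{-1}B_c(r)a_t=B_c(r+\partial t)$.

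For (d) let $c=1/100$, and put
\[
B=B_c(r),\quad B'=B_c(r'),\quad B''=B_{4c}(r\vee r'),\quad W=B_{4c}(q),\quad W^+=B_{10c}(q).
\]
For $g\in B^{-1}$ we have $B'g\subset W\subset W^+g$. For $h\in W$ the set $S_h=B^{-1}\cap(B')^{-1}h$ satisfies $S_hS_h^{-1}\subset B''$. By \eqref{mt},
\begin{align*}
\int\frac{\nu_x(B)\nu_x(B')}{\nu_x(B'')\nu_x(W^+)}\,d\mu
&=\iint_{B^{-1}}\frac{\nu_x(B'g)\,d\nu_x(g)}{\nu_x(B''g)\nu_x(W^+g)}\,d\mu\\
&\le\int\frac1{\nu_x(W)}\int_W\int_{S_h}\frac{d\nu_x(g)}{\nu_x(B''g)}\,d\nu_x(h)\,d\mu\le1 .
\end{align*}
Markov's inequality and (a) give (d).
\end{proof}

By (b) we may choose a version of $F$ that is Lipschitz in $r$ for every $x$.

\begin{proposition}\label{linear}
There are measurable functions $s_{ij}:X\to[0,1]$, $i\neq j$, such that for every $r\in\cC$,
\[
F(\tau r,\cdot)/\tau\longrightarrow s\cdot r:=\sum_{i\neq j}s_{ij}r_{ij}\quad\text{in $L^1$ as }\tau\to0 .
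\]
\end{proposition}
\begin{proof}
Call an interior point $r$ of $\cC$ \emph{good} if $F(\cdot,x)$ is differentiable at $r$ for almost every $x$. By the theorems of Rademacher and Fubini almost every $r$ is good. By Lemma \ref{basic}(c) the good set is invariant under adding $\partial t$.

Fix $i\ne j$, and let $\mathcal R$ be the set of good $r$ with $r_{ij}=0$ and all other off-diagonal entries positive. Let $r'\le r$ be in $\mathcal R$. Apply Lemma \ref{basic}(d) to $r'+he_{ij}$ and $r$, with $q=r'$, and let $h\to0^+$. This gives $\partial_{ij}F(r',\cdot)\ge\partial_{ij}F(r,\cdot)$. These derivatives take values in $[0,1]$. So they converge in $L^1$, as $r\to0$ in $\mathcal R$, to a function $s_{ij}$.

The function $s_{ij}$ is an $L^1$-limit of difference quotients of $F$, and $|F(r,a_tx)-F(r,x)|\ll\|t\|$. Since $a_t$ preserves $\mu$, it follows that $s_{ij}\circ a_t\to s_{ij}$ in $L^1$ as $t\to0$.

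Now let $r$ be any good point. Put $t_l=(r_{il}-r_{lj})/2$, shifted to have sum zero. The strict triangle inequalities show that $r+\partial t\in\mathcal R$. Since
\[
\partial_{ij}F(r,x)=\partial_{ij}F(r+\partial t,a_{-t}x),
\]
we get $\partial_{ij}F(r,\cdot)\to s_{ij}$ in $L^1$ as $r\to0$ through good points. Integrating along the ray from $0$ proves the proposition for almost every $r$. The Lipschitz property extends it to all of $\cC$.
\end{proof}

\section{Measure rigidity: proof of Theorem \ref{rigid}}\label{mr}

Let $N_\Delta$ denote the covering number at scale $\Delta$. We use Bourgain's projection theorem \cite{Bo}, in the form of \cite[Theorem 1]{He}.

\begin{theorem}\label{bourgain}
For $0<\alpha<2$ and $\kappa>0$ there is $\eps_0>0$ such that the following holds for small $\Delta$. Let $\mathcal A$ be a subset of the unit disc with $N_\Delta(\mathcal A)\ge\Delta^{-\alpha+\eps_0}$, and let $\vartheta$ be a random variable in $[-1,1]$. Suppose that for all $\varrho\ge\Delta$, all discs $\mathcal D$ of radius $\varrho$ and all intervals $\mathcal I$ of length $\varrho$,
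\[
N_\Delta(\mathcal A\cap\mathcal D)\le\Delta^{-\eps_0}\varrho^\kappa N_\Delta(\mathcal A),\qquad \mathbb P(\vartheta\in\mathcal I)\le\Delta^{-\eps_0}\varrho^\kappa .
\]
Then, with probability at least $1-\Delta^{\eps_0}$, every $\mathcal A'\subset\mathcal A$ with $N_\Delta(\mathcal A')\ge\Delta^{\eps_0}N_\Delta(\mathcal A)$ satisfies
\[
N_\Delta\{w-\vartheta p:(p,w)\in\mathcal A'\}\ge\Delta^{-\alpha/2-\eps_0}.
\]
\end{theorem}

\begin{lemma}\label{comm}
Almost everywhere, the following holds for distinct $i,j,l$. If $s_{jl}>0$, then either $s_{il}>s_{ij}$, or $s_{ij}=s_{il}\in\{0,1\}$.
\end{lemma}
\begin{proof}
Take $(i,j,l)=(1,2,3)$ and suppose that the statement fails. Then the support of the distribution of $s(x)$ contains a constant matrix $s$ with
\[
s_{23}>0,\qquad s_{13}\le s_{12},\qquad\alpha:=s_{12}+s_{13}\in(0,2).
\]
Let $z=(z_{12},z_{13},z_{23})\in[0,1]^3$ satisfy $z_{13}\le z_{12}+z_{23}$. Let $r(z)\in\cC$ have these three entries, with all other off-diagonal entries equal to $2$. Fix a small $\eps$ with $1/\eps\in\mathbb N$, and consider only $z\in\eps\Z^3$. Put $c_1=10^{-3}$ and $c_2=10^{-1}$.

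By Proposition \ref{linear}, for small standard $\tau$ and $\Delta=e^{-\tau T}$, there is an internal set $E$ of positive Loeb measure on which
\begin{equation}\label{reg}
\nu_x(B_c(\tau r(z)))=\Delta^{s\cdot r(z)+O(\eps)}\qquad\text{for all $z$ and for }c=c_1,c_2 .
\end{equation}
By Lemma \ref{basic}(a) we can fix $x\in E$ such that the set $\Psi=\{g\in B_{c_1}(\tau r(0)):gx\in E\}$ has $\nu_x(\Psi)=\Delta^{s\cdot r(0)+O(\eps)}$. Let $\mathbb P$ be the normalized restriction of $\nu_x$ to $\Psi$.

For $g\in\Psi$ put $p=g_{12}/g_{11}$, $w=g_{13}/g_{11}$ and $\vartheta=g_{23}/g_{22}$. Up to $O(\Delta^2)$, $g$ is a bounded diagonal matrix times the upper unipotent matrix with these three entries. So the entries of $g'g^{-1}$ at the places $12$, $13$ and $23$ are, up to factors $\asymp1$ and errors $O(\Delta^2)$,
\[
p'-p,\qquad w'-w-\vartheta(p'-p),\qquad\vartheta'-\vartheta .
\]
Define the \emph{$z$-cell} around $g$ to be the set of $g'\in\Psi$ for which these three numbers are bounded in absolute value by $\Delta^{z_{12}}$, $\Delta^{z_{13}}$ and $\Delta^{z_{23}}$. It agrees with $\Psi\cap B_c(\tau r(z))g$ up to bounded factors in the radii. Since $gx\in E$, \eqref{reg} applies to $\nu_x(B_c(\tau r(z))g)$. Writing $s\cdot z=s\cdot(r(z)-r(0))$, we deduce two facts.
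\begin{enumerate}
\item A $z$-cell has probability at most $\Delta^{s\cdot z-O(\eps)}$.
\item If $z'\le z$, then a $z'$-cell is covered by $\Delta^{-s\cdot(z-z')-O(\eps)}$ $z$-cells.
\end{enumerate}
For (2), take a maximal disjoint family of boxes $B_{c_1}(\tau r(z))g$ with $g$ in the $z'$-cell. Their union lies in $O(1)$ boxes $B_{c_2}(\tau r(z'))g'$ with $g'\in\Psi$, and we compare $\nu_x$-measures.

Let $\mathcal A$ be the image of $\Psi$ under $(p,w)$. The $(u,u,0)$-cells are, up to bounded factors, the preimages of discs of radius $\Delta^u$. So (1) and (2) give $N_\Delta(\mathcal A)=\Delta^{-\alpha+O(\eps)}$ and $N_\Delta(\mathcal A\cap\mathcal D)\le\Delta^{-O(\eps)}\varrho^\alpha N_\Delta(\mathcal A)$. The $(0,0,u)$-cells give $\mathbb P(\vartheta\in\mathcal I)\le\Delta^{-O(\eps)}\varrho^{s_{23}}$. For small $\eps$, Theorem \ref{bourgain} therefore applies with $\kappa=\min(\alpha,s_{23})$.

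By (2), $\Psi$ is covered by $\Delta^{-s_{23}-O(\eps)}$ cells of type $(0,0,1)$. So, with probability at least $1/2$, the $(0,0,1)$-cell around $g$ has probability at least $\Delta^{s_{23}+O(\eps)}$. Let $\mathcal A'\subset\mathcal A$ be the image of such a cell. By (1) with $z=(1,1,1)$ we have $N_\Delta(\mathcal A')\ge\Delta^{-\alpha+O(\eps)}$. By (2) with $z'=(0,0,1)$ and $z=(0,1,1)$,
\[
N_\Delta\{w-\vartheta p:(p,w)\in\mathcal A'\}\le\Delta^{-s_{13}-O(\eps)}\le\Delta^{-\alpha/2-O(\eps)} .
\]
For small $\eps$ this contradicts Theorem \ref{bourgain}.
\end{proof}

\begin{corollaryproof}
\end{corollaryproof}
\begin{proposition}\label{full}
Almost everywhere, $s_{ij}=1$ for all $i\ne j$.
\end{proposition}
\begin{proof}
For a cut $J$, let $r^J\in\cC$ have entry $1$ at the pairs separated by $J$ and $0$ elsewhere. Then $B_J(\tau T)=B_{1/100}(\tau r^J)$. Hypothesis (ii), Lemma \ref{basic}(a) and the multiplicity bound used for Lemma \ref{basic}(c) give $F(\tau r^J,x)\ge\theta\tau$ for arbitrarily small $\tau$. Hence $s\cdot r^J\ge\theta$.

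Also $F(\partial t,x)=F(0,a_tx)=0$, so $s\cdot\partial t=0$ for all $t$. This says that $\sum_{i\in J,j\notin J}s_{ij}=\sum_{i\in J,j\notin J}s_{ji}$, and so both sums are positive. Thus the directed graph with edges $\{(i,j):s_{ij}>0\}$ is strongly connected. It is transitive by Lemma \ref{comm}, hence complete. Given $i\neq j$, choose a third index $l$. Lemma \ref{comm} gives $s_{il}\ge s_{ij}\ge s_{il}$, and then $s_{ij}=1$.
\end{proof}

Let $a(\ell)=\diag(e^{(n-1)\ell/n},e^{-\ell/n},\dots,e^{-\ell/n})$. The following large deviation estimate is of a standard kind. We include a proof, using a random walk as in \cite{KKLM}.

\begin{lemma}\label{ld}
Let $f$ be a compactly supported continuous function plus a constant, with $|f|\le1$ and $\int f\,d\mu_X=0$. Let $0<\eps<1/2$. There is $\ell>0$ such that for all $N$,
\[
\mu_X\Bigl\{x:\frac1N\sum_{j=1}^Nf(a(j\ell)x)>5\eps\Bigr\}\ll e^{-\eps^2N}.
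\]
\end{lemma}
\begin{proof}
For $w\in\R^{n-1}$ let $u(w)$ be the unipotent matrix with first row $(1,w)$. Choose a cube $Q$ centred at $0$ such that $|f(u(w)x)-f(x)|\le\eps$ for $w\in4Q$. Let $P_0\psi(x)$ be the average of $\psi(a(\ell_0)u(w)x)$ over $w\in Q$. By \cite[\S3]{KKLM}, for a large $\ell_0$ there are a proper continuous function $V\ge1$ and a constant $b$ with $P_0V\le V/4+b$. Then $P_0^jV\le4^{-j}V+2b$. Applying the invariance of $\mu_X$ to truncations of $V$ shows that $V$ is integrable. By equidistribution of expanding horospheres \cite{KM}, $P_0^jf\to0$ uniformly on compact sets.

Put $\beta=\eps^2/(4b)$ and $W=1+\beta V$. Choose $j$ so that $P=P_0^j$ satisfies $Pf\le\eps$ on $\{\beta V\le2\eps\}$, and let $\ell=j\ell_0$. Then
\[
P(e^{\eps f}W)\le1+\eps Pf+2\eps^2+\beta V/2\le e^{3\eps^2}W .
\]
The operator $P$ describes a random walk $y_i=a(\ell)u(w_i)y_{i-1}$ with $w_i\in2Q$. Start it with $y_0$ distributed according to $\mu_X$. By the last inequality, $\sum_{i=1}^Nf(y_i)>4\eps N$ has probability $O(e^{-\eps^2N})$. Finally, the point $x=u(\sum_{i\le N}e^{-(i-1)\ell}w_i)y_0$ has distribution $\mu_X$, and $a(i\ell)x\in u(4Q)y_i$ for $1\le i\le N$.
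\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Since the ultrafilter is arbitrary and $f$ may be replaced by $-f$, it suffices to rule out $\int f\,d\mu\ge8\eps$ for $f$ and $\eps$ as in Lemma \ref{ld}. Let $\ell$ be given by that lemma. Let $r\in\cC$ have $r_{1j}=1$ for $j\ne1$ and all other entries $0$. For a small standard $\tau$ put $N=\lfloor\tau T/\ell\rfloor$ and $B=B_c(\tau r)$. Let $Z_u$ be the set where $N^{-1}\sum_{j\le N}f(a(j\ell)x)>u$.

By $A$-invariance, $\mu(Z_{6\eps})\ge2\eps$. We have $a(j\ell)Ba(-j\ell)\subset B_c(0)$ for $j\le N$. So $BZ_{6\eps}\subset Z_{5\eps}$ if $c$ is small enough in terms of $f$ and $\eps$. By Propositions \ref{linear} and \ref{full}, for small $\tau$ the set
\[
E=\{x\in Z_{6\eps}:\ \nu_x(B^{-1}B)\le e^{-(n-1)\tau T}e^{\eps^2N/2}\}
\]
has $\mu(E)\ge\eps$. Unfolding gives
\[
\mu(E)\operatorname{vol}(B)=\int_X\nu^E_z(B^{-1})\,d\mu_X(z)\le\mu_X(BE)\sup_{x\in E}\nu_x(B^{-1}B).
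\]
Since $\operatorname{vol}(B)\asymp e^{-(n-1)\tau T}$, Lemma \ref{ld} gives $\mu(E)\ll e^{-\eps^2N/2}$. This is infinitesimal, a contradiction.
\end{proof}

\section{Hecke neighbours and typical conductors}\label{hecke}

From now on $n\ge3$ is prime.

\begin{lemma}\label{sep}
There is $R=R(n)$ with the following property. Let $q$ be a large prime, let $J$ be a cut, and let $B=B_J(R\log q)$. Let $a\in A$ satisfy $a_{ii}/a_{jj}=q^R$ for all $i\in J$, $j\notin J$. Suppose that $\lambda_1\ge1/q$ at each of $x$, $ax$ and $a^{-1}x$. Then there are only $O_n(1)$ elements $g\in BB^{-1}$ with $q^ngx\subset x$.
\end{lemma}
\begin{proof}
In this proof, exponents $O(1)$ depend only on $n$ and not on $R$. Call an endomorphism $\gamma$ of the lattice $x$ \emph{tame} if $\gamma$, $a\gamma a^{-1}$ and $a^{-1}\gamma a$ have norm at most $q^{O(1)}$. The elements $q^ng$ in question are tame. So are polynomials in them of bounded degree whose integer coefficients are of size $q^{O(1)}$.

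\emph{A nonzero tame $\gamma$ is invertible over $\Q$.} Suppose that it has rank $r$ with $0<r<n$. Then $\wedge^r\gamma=w\otimes w^*$, with nonzero decomposable vectors $w\in\wedge^rx$ and $w^*\in\wedge^rx^*$. By Minkowski's theorem, such vectors have length at least $q^{-O(1)}$, and so do their images under $a^{\pm1}$. Tameness then gives $\|a^{\pm1}w\|\le q^{O(1)}$. The eigenvalues of $a$ on $\wedge^r\R^n$ have the form $q^{R(j-r|J|/n)}$ with $j\in\Z$. As $n$ is prime, $r|J|/n$ is not an integer. Hence $\|w\|\le q^{O(1)-R/n}$, which is impossible for large $R$.

Suppose that some $\gamma=q^ng$ is not scalar; otherwise there is nothing to prove. Let $P$ be an irreducible factor of its characteristic polynomial. Then $P(\gamma)$ is tame and singular, hence zero. So $\Q[\gamma]$ is a field, and it has degree $n$.

Suppose that another such element $\gamma'$ does not commute with $\gamma$. The algebra generated by the two acts irreducibly on $\Q x$. Its commutant is a proper subfield of $\Q[\gamma]$, hence equals $\Q$. So it is the full matrix algebra, and it is spanned by $n^2$ words of bounded length in $\gamma$ and $\gamma'$. These words are tame, so their entries at the pairs separated by $J$ are at most $q^{O(1)-R}$. Their determinant, as $n^2$ vectors of the unimodular lattice $\operatorname{End}(x)$, is then at most $q^{O(1)-R}<1$. This is a contradiction.

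Thus all the elements $q^ng$ are integers of the field $\Q[\gamma]$. They have norm $q^{n^2}$, and all their conjugates have size $\asymp q^n$. There are $O_n(1)$ ideals of this norm. Two generators of the same ideal differ by a unit with bounded conjugates, and there are $O_n(1)$ such units.
\end{proof}

Fix $u_0\in\mathcal U\setminus\{1\}$. Its conjugates are distinct. For each rational prime $q$ fix a prime of $L$ above it, and let $o(q)$ be the least of the orders of $\sigma_i(u_0)/\sigma_j(u_0)$, $i\ne j$, modulo that prime. Let $e(m)$ be the exponent of the group $(\cO/cm^n\cO)^\times$.

\begin{lemma}\label{typical}
Every set of positive upper density contains a sequence $m_i\to\infty$ with the following properties.
\begin{enumerate}[\rm(a)]
\item For every $\eta>0$ there is $\delta>0$ such that, for large $i$, the part of $m_i$ composed of primes below $m_i^\delta$ is at most $m_i^\eta$.
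\item For every $\delta>0$ and large $i$, each prime $q\mid m_i$ with $q\ge m_i^\delta$ satisfies
\[
q^2\nmid m_i,\qquad o(q)\ge q^{1/3},\qquad\gcd(q^{n!}-1,e(m_i/q))\le q^{1/12}.
\]
\item There are arbitrarily small $\tau>0$ for which one can find primes $q_i\mid m_i$ with $\log q_i/\log m_i\to\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m$ be uniform in $[1,Y]$, with $Y\to\infty$. The logarithm of the part of $m$ composed of primes below $Y^\delta$ has mean $O(\delta\log Y)$. So (a) fails, for given $\eta$ and $\delta$, with probability $O(\delta/\eta)$. By the Tur\'an--Kubilius inequality, $m$ has no prime factor in $[Y^{\delta'},Y^\delta]$ with probability $O(1/\log(\delta/\delta'))$.

We claim that, for fixed $\delta$, (b) fails with probability $o(1)$. This is clear for the condition $q^2\nmid m$. For the second condition we use the classical argument of \cite{EM}. The primes $q\le Z$ with $o(q)<q^{1/3}$ divide the product of the norms of $\sigma_i(u_0)^l-\sigma_j(u_0)^l$ over $l\le Z^{1/3}$ and $i\ne j$. So there are $O(Z^{2/3})$ of them, and the sum of their reciprocals converges.

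For the third condition, fix a prime $q\in[Y^{\delta/2},Y]$ and condition on $m=qm'$. Suppose that a prime power $d$ divides $e(m')$. Then either $d\mid(c\,m'^n)^n$, or $d\mid l^{n!}-1$ for some prime $l\mid cm'$. Such primes $l$ lie in $O(1)$ classes modulo $d$ and exceed $d^{1/n!}$. By the Brun--Titchmarsh inequality,
\[
\mathbb P(d\mid e(m'))\ll d^{-b}\log\log Y\quad\text{for some }b=b(n)>0 .
\]
Let $\Lambda$ be the von Mangoldt function, and split the sum $\sum_{d\mid q^{n!}-1}\Lambda(d)\,\mathbb P(d\mid e(m'))$ at $d=\sqrt{\log Y}$. This shows that the mean of $\log\gcd(q^{n!}-1,e(m'))$ is $o(\log Y)$, uniformly in $q$. Since $\sum1/q=O_\delta(1)$ over our range of $q$, the claim follows from Markov's inequality.

Now choose countably many parameters in (a) and (c), with $\eta\to0$ and $\delta\to0$, so that the sum of the failure probabilities is less than the given upper density. Choose $m_i$ in the given set satisfying the first $i$ of these conditions, and (b) for $\delta=1/i$. A diagonal subsequence makes the ratios in (c) converge.
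\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{best}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $f\in C_c(X)$ and $\eps>0$. Call $m$ \emph{bad} if $|\int f\,d\mu_M-\int f\,d\mu_X|>\eps$ for some lattice $M$ of level $m$. It suffices to show that the bad integers have density zero. The set $\mathcal M$ is then obtained by a diagonal argument over countably many pairs $(f,\eps)$.

Suppose that they do not. Take a sequence of bad integers $m_i$ as in Lemma \ref{typical}, with corresponding lattices $M_i$. We verify the hypotheses of Theorem \ref{rigid} for $\mu_i=\mu_{M_i}$ and $T_i=\log m_i$, which gives a contradiction. We drop the index $i$.

\emph{Hypothesis} (i). The index $I=[\cO:M]$ satisfies $m^{n-1}\le I\le cm^n$. The measure $\mu_M$ is the distribution of $ax_{uM}$, where $a$ is uniform in a fixed bounded fundamental domain for $\sigma(\mathcal U)$ in $A$, and $u$ is uniform in $H$. If $\lambda_1(ax_{uM})\le m^{-\eta}$, then $uM$ contains $v\ne0$ with
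\[
\|\sigma(v)\|\ll I^{1/n}m^{-\eta}\ll m^{1-\eta}.
\]
By Lemma \ref{typical}(a,b), there is $\delta>0$ such that the product of the primes $p\mid m$ with $p\ge m^\delta$ is at least $m^{1-\eta/2}$. So $v\notin p\cO$ for one of these primes, of which there are at most $1/\delta$. Each of them has $o(p)\ge m^{\delta/3}$. Theorem \ref{short}, with $\rho=\delta/(4n)$ and with $\eta/(2n)$ in place of $\eta$, shows that the proportion of such $u$ tends to zero.

\emph{Hypothesis} (ii). Let $\tau$ and $q=m^{\tau+o(1)}$ be as in Lemma \ref{typical}(c). Put
\[
u_1=u_0^{e(m/q)},\qquad b=\diag(\sigma(u_1))\in A .
\]
We have $u_1\equiv1$ modulo $c(m/q)^n$, and $cm^n\cO\subset M$. Hence $q^nu_1^jM\subset M$ for all $j\in\Z$. If $u_1^jM=M$, then $u_1^j\xi\in\Z\xi+q\cO$, so $u_1^j$ is congruent to a rational integer modulo $q$. By Lemma \ref{typical}(b) this forces $j=0$ or $|j|\ge q^{1/4}$. Thus, for every $z\in Ax_M$, we have $q^nb^jz\subset z$ for all $j$, and the lattices $b^jz$ with $0\le j<q^{1/4}$ are distinct.

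Fix a cut $J$, and let $R$, $a$ and $B$ be as in Lemma \ref{sep}. Let $E$ be the set of points that satisfy the hypothesis of that lemma. By (i) and $A$-invariance, $\mu_M(E)\to1$. Let $x\in X$ and $z\in Ax_M$. Suppose that $b^{j_0}z$ and $b^jz$ both lie in $E\cap Bx$. Then $b^jz=g\,b^{j_0}z$ with $g\in BB^{-1}$, and $q^ng$ maps $b^{j_0}z$ into itself. By Lemma \ref{sep}, at most $O(1)$ values of $j\in[0,q^{1/4})$ satisfy $b^jz\in E\cap Bx$. Integrating over $z$ and using $b$-invariance gives
\[
\mu_M(E\cap Bx)\ll q^{-1/4}.
\]
This is hypothesis (ii), with $(R+1)\tau$ in place of $\tau$ and with $\theta=1/(5(R+1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{best}]
Let $\Lambda_{\vec\alpha}=\{(\mathbf p-q\vec\alpha,q):\mathbf p\in\Z^{n-1},\,q\in\Z\}$. Its trajectory under $\diag(e^t,\dots,e^t,e^{-(n-1)t})$ is asymptotic to a trajectory in a translate of a periodic $A$-orbit. We use \cite[Theorem 14.2]{SW}, as is done in \cite{SZ}. It says that if the periodic measures on these translates converge to $\mu_X$ along a sequence of vectors $\vec\alpha$, then $\nu^{\vec\alpha}_{\rm best}\to\nu_{\rm best}$ along that sequence.

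We identify the translate. Let $\sigma_n$ be the identity embedding, let $M=\Z+\sum\alpha_i\Z$, and let $S=(\sigma_j(\alpha_i)-\alpha_i)_{j,i<n}$. The dual lattice of $\Lambda_{\vec\alpha}$ consists of the vectors
\[
\bigl(S^{-1}(\sigma_j(\omega)-\omega)_{j<n},\ \omega\bigr),\qquad\omega\in M .
\]
It differs from $h\sigma(M)$, where $h=\diag(S^{-1},1)$, by a unipotent matrix which the dual flow contracts. So the translate is the image of $hAx_M$ under duality, where $h$ acts on lattices up to scaling.

Replacing $\vec\alpha$ by $m\vec\alpha$ replaces $S$ by $mS$, and this changes $h$ only by a scalar and an element of $A$. The translate for $m\vec\alpha$ is therefore the dual of $hAx_{M(m)}$, where $M(m)=\Z+\sum m\alpha_i\Z$ and $h$ does not depend on $m$. Both duality and $h$ preserve $\mu_X$, so the result follows from Theorem \ref{main}.
\end{proof}

\end{document}
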